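# Convex Optimization: Nearly Optimal Oracle Complexity in Subcubic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In black-box convex optimization we must minimize a convex function of $d$ variables that is accessible only through its values and subgradients. At high accuracy, about $d$ oracle calls are necessary and sufficient. The fastest known algorithms attaining this bound spend quadratic time per call, and so take cubic time overall [Lee, Sidford and Wong FOCS'15; Jiang, Lee, Song and Wong STOC'20].

We give a randomized algorithm that makes $\tilde O(d)$ oracle calls and uses $d^{11/4+o(1)}$ further arithmetic operations, up to factors polylogarithmic in the accuracy. The same bounds hold for linear optimization over a convex body given by a separation oracle and an interior ball. We also obtain a weakly polynomial algorithm for submodular function minimization with $\tilde O(n^2)$ evaluations and subcubic overhead.

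The algorithm adapts the implicit two-level inverse maintenance of van den Brand, Nanongkai and Saranurak [FOCS'19]. An oracle cannot be queried at an implicit point. We show, however, that such a point *plus Gaussian noise* can be sampled exactly in subquadratic time, and that these noisy queries still yield useful cuts.

## 1 Introduction

In the *convex minimization* problem we are given a convex, 1-Lipschitz function $f:\mathbb R^d\to\mathbb R$ that has a minimizer $x^*$ in the unit ball. An oracle returns the value and a subgradient of $f$ at any query point. The goal is a point whose value is within $\varepsilon$ of the minimum. We count *oracle calls* and *other arithmetic operations*, and both should depend only polylogarithmically on $1/\varepsilon$. The notation $\tilde O$ hides powers of $\log(d/\varepsilon)$.

The number of oracle calls is well understood: $\Omega(d\log(1/\varepsilon))$ are needed at high accuracy [NY83], and Vaidya's cutting plane method makes $\tilde O(d)$ [Vai89]. His method needs $\tilde O(d^{\omega+1})$ operations, where $\omega$ is the matrix multiplication exponent. Lee, Sidford and Wong [LSW15] reduced this to $\tilde O(d^3)$. Jiang, Lee, Song and Wong [JLSW20] removed the extra logarithms and gave evidence that a cutting plane method cannot spend less than quadratic time per call.

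The obstacle is easy to describe. After receiving a subgradient $g$, these methods move the query point along $H^{-1}g$, where $H$ is a dense matrix. The next subgradient is revealed only after this product has been used. This is the setting of the Online Matrix-Vector (OMv) conjecture [HKNS15], which predicts essentially quadratic time per product even when the matrix never changes.

*Is cubic time the price of a nearly optimal number of oracle calls?* We show that it is not.

### 1.1 Our Results (Details in Section 4)

**Convex minimization.** Table 1 compares our main result, Theorem 4.1, with earlier bounds. To our knowledge, it is the first algorithm that combines a nearly linear number of oracle calls with truly subcubic time.

| Algorithm | Oracle calls | Other operations |
|---|---|---|
| Ellipsoid method (see [NY83]) | $d^2$ | $d^4$ |
| [Vai89] | $d$ | $d^{\omega+1}$ |
| [LSW15, JLSW20] | $d$ | $d^3$ |
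| **Theorem 4.1** | $d$ | $d^{11/4}+d^{\omega+1/2}$ |

*Table 1: Bounds up to factors $d^{o(1)}$ and powers of $\log(d/\varepsilon)$. Our exponent is $2.75$ by the recent bound $\omega\le 9/4$ [Ope26, Pas26]. It is below $2.872$ with the earlier bound of [ADW+25].*

**Applications.** We obtain the same bounds for optimizing a linear function over a convex body with a separation oracle and a known interior ball (Corollary 4.5). For submodular function minimization on $n$ elements, we reduce the additive $n^3$ term in the weakly polynomial bound of [LSW15] to $n^{11/4+o(1)}$ (Corollary 4.6).

**Techniques (more in Section 2).** Van den Brand, Nanongkai and Saranurak [BNS19] represent a changing inverse by an old inverse, an explicit correction, and an *implicit* correction. The explicit correction is updated in batches by fast matrix multiplication. Of the implicit correction they invert only a small core block, whose entries are supplied on demand.

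We use this architecture for the matrix $H$. It does not apply as it stands, because $H$ changes by arbitrary symmetric rank-one terms. Indeed, [BNS19] derive a quadratic lower bound from OMv once both rows and columns may change. We therefore only estimate the core block, and we output a random point centered at the desired one.

**Scope.** Our algorithm is randomized and works in the real arithmetic model. Its number of oracle calls exceeds that of [JLSW20] by polylogarithmic factors. It needs function values or an interior point, so it does not cover the pure feasibility problem, which [JLSW20] also solve.

### 1.2 Other Related Work

**Inverse maintenance in optimization.** Lazy updates lead to linear programming in about matrix multiplication time [CLS19], and Jiang, Song, Weinstein and Zhang [JSWZ21] use several levels of them. In linear programming all constraint normals are part of the input and can be multiplied by the inverse in advance. Here they arrive online.

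**Ideas that we use.** Our cutting plane scheme is related to analytic center methods [AV95]. Its determinant argument is familiar from [Vai89] and from the second-order perceptron [CCG05]. Gaussian perturbation of queries is standard in parallel convex optimization [DBW12, BJL+19]. Querying between a retained point and a newly proposed point is a device from accelerated methods (see e.g. [Lan15]). Representing a covariance by samples goes back at least to the ensemble Kalman filter [Eve94]. Lemma 3.3 is a standard argument from the study of matrix-vector queries (see e.g. [SWYZ19]).

## 2 Overview of Our Algorithm

**A cutting plane scheme with few changes (details in Section 4.1).** We keep affine functions $\ell_i$, called *cuts*, that are positive at $x^*$. The *center* $c$ minimizes
$$\Phi(z)=\|z\|^2+\sum_i(1-\ell_i(z))^2,$$
and $H$ is half the Hessian of $\Phi$. Each round adds one cut that passes near $c$. A cut whose value has become large is scaled down in a way that preserves the gradient. There are only $\tilde O(d)$ additions and rescalings in total.

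**Keeping the center implicit (details in Section 4.3).** We recompute $H^{-1}$ after every $k\approx d^{3/4}$ changes, and call the time in between an *epoch*. Within an epoch, new normals are multiplied by the old inverse in batches of $T\approx d^{1/4}$. Each batch costs $d^{2+o(1)}$.

For the cuts that are still waiting, we estimate only their $T\times T$ Gram matrix under the inverse. This determines an approximate center $x$, but only implicitly. We know the values of the waiting cuts at $x$, and we do not know its coordinates.

**Sampling an implicit point.** The unknown part $w$ of $x$ is the shortest vector that has prescribed inner products with the waiting normals. Its length is at most $T$. Take $\tilde O(T^2)$ Gaussian vectors, which can be prepared in bulk, and find a linear combination of them that has the prescribed inner products. This combination is *exactly* $w$ plus Gaussian noise orthogonal to those normals.

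There is no conflict with OMv, since the noise can be much longer than $w$.

**Tolerating the noise (details in Section 4.2).** The noise has length about $\sqrt d$ in the norm of $H$, whereas a useful cut must pass within a small constant distance of $x$. A subgradient at the noisy point could simply point along the noise.

We therefore query at
$$(1-\theta)y+\theta(x+\text{noise}),\qquad \theta=d^{-1/2},$$
where $y$ is an *anchor* around which $f$ is at most $\lambda$ with probability at least $1/2$. If the observed values are sufficiently below $\lambda$, we move the anchor and lower $\lambda$. This happens $\tilde O(\sqrt d)$ times per epoch.

Otherwise we use concentration of measure. The drawn noise is very close to a noise vector that is good for the anchor. Comparing the two cancels almost all of the noise, and shows that the cut passes close to $x$.

**Summary.** Each of the $\tilde O(d)$ rounds costs about $dk+d^2/T+dT^3\approx d^{7/4}$. There are $\tilde O(d^{3/4})$ anchor moves in total, each costing about $d^2$.

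## 3 Preliminaries

**Notation.** For a positive definite $H$ we write $\|z\|_H=\sqrt{z^\top Hz}$. The pseudoinverse of $G$ is $G^+$. We write $\tilde G\in(1\pm\gamma)G$ for $(1-\gamma)G\preceq\tilde G\preceq(1+\gamma)G$.

Let $0<\varepsilon<1/2$ and $L=\lceil\log_2(d/\varepsilon)\rceil$. The notation $O^*$ hides factors $d^{o(1)}L^{O(1)}$. For a sufficiently large constant $C$, we fix
$$\eta=\tfrac1{200},\quad \zeta=C\sqrt L,\quad \rho=\frac{\eta}{4\zeta},\quad \theta=d^{-1/2},\quad T=\lceil d^{1/4}\rceil,\quad k=\lceil d^{3/4}\rceil .$$
"With high probability" (w.h.p.) means with failure probability $2^{-\Omega(CL)}$. We take union bounds over $\operatorname{poly}(d,L)$ such events.

**Model.** Real arithmetic, comparisons, square roots and drawing a standard Gaussian number have unit cost. A *$\delta$-oracle* for $f$ answers a query $p$ with an affine function $\Lambda\le f$ such that $\Lambda(p)\ge f(p)-\delta$. Exact values and subgradients give a $0$-oracle. If $f$ is 1-Lipschitz, the gradient of $\Lambda$ has norm at most 1.

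**Fast matrix multiplication.** Multiplying or inverting $n\times n$ matrices takes $n^{\omega+o(1)}$ operations. Multiplying an $n\times n$ matrix by an $n\times\lceil n^{1/4}\rceil$ matrix takes $n^{2+o(1)}$ operations [Cop97].

**Gaussian vectors.** If $U$ is a subspace of $\mathbb R^d$ equipped with an inner product, $\mathcal N(U)$ denotes its standard Gaussian distribution.

**Fact 3.1** (see [Led01]). *Let $Z\sim\mathcal N(U)$, and measure lengths in the inner product of $U$. Each of the following fails with probability at most $2e^{-\zeta^2/2}$:*

1. *$\|Z\|\le\sqrt d+\zeta$.*
2. *A fixed linear functional of norm at most 1 has absolute value at most $\zeta$ at $Z$.*
3. *$Z$ is within distance $\zeta$ of a fixed closed set of probability at least $1/2$.*

**Fact 3.2** ([DS01]). *With probability at least $1-2e^{-\zeta^2/2}$, all singular values of an $s\times q$ standard Gaussian matrix, $s\ge q$, lie in $\sqrt s\pm(\sqrt q+\zeta)$.*

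**Lemma 3.3.** *Let $0<\gamma<1$ and $s\ge9(\sqrt q+\zeta)^2/\gamma^2$. Let $Y$ have $s$ independent centered Gaussian columns with covariance $H^{-1}$. Suppose an algorithm accesses $Y$ only through at most $q$ products $Y^\top b_1,Y^\top b_2,\dots$, where the $b_i$ may be chosen adaptively. Then w.h.p. every $b$ in their span satisfies*
$$\|Y^\top b\|^2/s\in(1\pm\gamma)\|b\|_{H^{-1}}^2 .$$

*Proof.* Write $Y=H^{-1/2}\Gamma$ with $\Gamma$ standard Gaussian. Orthonormalize the vectors $H^{-1/2}b_i$ in order, skipping dependent ones, to get $u_1,u_2,\dots$.

Each $u_i$ is determined by $\Gamma^\top u_1,\dots,\Gamma^\top u_{i-1}$ and by randomness independent of $\Gamma$. Given these, $\Gamma^\top$ is still standard Gaussian on the orthogonal complement of $u_1,\dots,u_{i-1}$. So the $\Gamma^\top u_i$ are independent standard Gaussian vectors. Pad them to $q$ columns and apply Fact 3.2. ∎

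**Lemma 3.4.** *Let $U'\subseteq U$ carry the same inner product, and let $S\subseteq U$ be closed and convex. If $S$ has probability at least $3/4$ under $\mathcal N(U)$, then it has probability at least $1/2$ under $\mathcal N(U')$.*

*Proof.* Let $Z'\sim\mathcal N(U')$, and let $Z''$ be an independent standard Gaussian on the orthogonal complement of $U'$ in $U$. Both $Z'+Z''$ and $Z'-Z''$ have law $\mathcal N(U)$. With probability at least $1/2$ both lie in $S$, and then so does their midpoint $Z'$. ∎

## 4 Convex Minimization

This section proves our main result.

**Theorem 4.1.** *Let $f:\mathbb R^d\to\mathbb R$ be convex and 1-Lipschitz, with a minimizer $x^*$ of norm at most 1. Given an $(\varepsilon/\sqrt d)$-oracle for $f$, a randomized algorithm finds a point $p$ with $f(p)\le f(x^*)+4\varepsilon$, with probability at least $1-\varepsilon/d$.*

*It makes $O(dL^3+d^{3/4}L^4)=\tilde O(d)$ oracle calls, all at points of norm $O(\sqrt{dL})$, and uses $O^*(d^{11/4}+d^{\omega+1/2})$ other operations. For $\omega\le9/4$ the latter bound is $O^*(d^{11/4})$.*

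Until the end of Section 4.4 we consider the following task. We are given a target $\tau\ge f(0)-2$ and are promised that
$$f(x^*)\le\tau-\varepsilon. \tag{1}$$
We must find $p$ with $f(p)\le\tau+2\varepsilon$. Theorem 4.1 will follow by binary search.

### 4.1 Cuts Near the Center Suffice

The state of the scheme is a list of cuts $\ell_1,\dots,\ell_m$, initially empty. Let $a_i$ be the gradient, or *normal*, of $\ell_i$. Define
$$\Phi(z)=\|z\|^2+\sum_i(1-\ell_i(z))^2,\qquad H=I+\sum_i a_ia_i^\top,\qquad c=\operatorname{argmin}\Phi .$$
Then $\Phi(z)=\Phi(c)+\|z-c\|_H^2$ and $\|a_i\|_{H^{-1}}\le1$. Taking half the gradient gives
$$H(z-c)=z-\sum_i(1-\ell_i(z))a_i. \tag{2}$$

To *soften* a cut $\ell$ at a point $x$ means to multiply it by $(1-s)/s$, where $s=\ell(x)$. Its value at $x$ becomes $1-s$. Its contribution to (2) at $z=x$ does not change.

A *valid round* consists of three steps.

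* **(R1)** Choose $x$ with $\|x-c\|_H\le\eta$.
* **(R2)** Soften some cuts at $x$. These must include all cuts with $\ell_i(x)>2/3$ and none with $\ell_i(x)<3/5$. Let $H',c'$ be the resulting matrix and center.
* **(R3)** Obtain a vector $g$ with $\|g\|\le1$ and
$$\langle g,x-x^*\rangle\ge\varepsilon-\eta\|g\|_{H'^{-1}}. \tag{3}$$
Add a cut $\ell$ with normal $a=-Dg$, $D>0$, such that $\|a\|_{H'^{-1}}\in[\eta/2,\eta]$ and $\ell(x)\in[\eta^2,3\eta^2]$. Let $H'',c''$ be the resulting matrix and center.

**Lemma 4.2.** *Any sequence of valid rounds contains $O(dL)$ rounds and $O(dL)$ softenings. In each round, $\|x\|=O(\sqrt{dL})$ and*
$$\|x-c'\|_{H'}\le3\eta,\qquad \|x-c''\|_{H''}\le4\eta. \tag{4}$$

*Proof.*

**Movement.** We prove (4) together with the invariant that $\ell_i(c)\le0.7$ for all $i$ between rounds.

By the invariant and (R1), $\ell_i(x)\le3/4$. So each softening factor is at least $1/3$, and $H'\succeq H/9$. By (2), $H'(x-c')=H(x-c)$, which gives the first bound in (4). Next,
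$$H''(x-c'')=H'(x-c')-(1-\ell(x))a$$
and $H''\succeq H'$, which gives the second bound.

After the round every cut is at most $2/3$ at $x$. It is therefore at most $2/3+4\eta<0.7$ at $c''$.

**The cuts are positive at $x^*$.** By (3), a new cut satisfies
$$\ell(x^*)=\ell(x)+D\langle g,x-x^*\rangle\ge\eta^2+D\varepsilon-\eta^2\ge\varepsilon\|a\|.$$
Softening preserves the inequality $\ell(x^*)\ge\varepsilon\|a\|$.

**Upper bound on the potential.** Consider the state after $m$ rounds, and let $r_i=1-\ell_i(c)\ge0.3$. By (2), $c=\sum_i r_ia_i$. Hence
$$\sum_i r_i\ell_i(x^*)=\sum_i r_i(1-r_i)+\langle c,x^*-c\rangle .$$
Since $\Phi(c)=\|c\|^2+\sum_i r_i^2$, we get
$$\Phi(c)+2\sum_i r_i\ell_i(x^*)=\sum_i(2r_i-r_i^2)+2\langle c,x^*\rangle-\|c\|^2\le m+1 .$$
All terms on the left are nonnegative, so
$$\|c\|^2\le\Phi(c)\le m+1,\qquad \sum_i\|a_i\|\le 2(m+1)/\varepsilon. \tag{5}$$

**Lower bound on the potential.** A softening increases $\Phi(x)$ by $s^2-(1-s)^2\ge1/5$. The new cut increases it by at least $1-6\eta^2$. By (4), the new minimum is at most $16\eta^2$ below the new value at $x$.

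So after $m$ rounds with $R$ softenings, $\Phi(c)\ge(1-22\eta^2)m+R/5$. Together with (5) this gives
$$R\le110\eta^2m+5\le m/2+5 .$$

**Number of rounds.** At least $m/2-5$ cuts have never been softened. Add their terms $a_ia_i^\top$ to $I$ in order of insertion. The partial sum before cut $i$ is dominated by the matrix $H'$ of the round that inserted $i$. Thus each term multiplies the determinant by at least $1+\eta^2/4$. By (5),
$$(m/2-5)\ln(1+\eta^2/4)\le\ln\det H\le d\ln\big(1+4(m+1)^2/\varepsilon^2\big).$$
This forces $m=O(dL)$. The bound on $\|x\|$ follows from (5), (R1) and $H\succeq I$. ∎

### 4.2 Noisy Centers Imply Cuts

We now show how to obtain (3) from noisy copies of $x$. The rounds are grouped into epochs, and we assume two properties that Section 4.3 will provide.

* There is a subspace $V$ that only shrinks during an epoch, and on which the inner product given by $H$ does not change. The distribution $\mathcal N(V)$ refers to this inner product.
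* We can draw independent samples $x+\rho Z$ with $Z\sim\mathcal N(V)$.

We keep an anchor $(y,\lambda)$, which is set to $(0,\tau+3)$ at the start of each epoch.

> **Algorithm 1: Separate$(x)$**
>
> 1. Repeat $\lceil CL\rceil$ times:
>    * Draw a fresh sample and set $p=(1-\theta)y+\theta(x+\rho Z)$.
>    * Query the oracle at $p$ and receive $\Lambda$.
>    * If $\Lambda(p)>(1-\theta)\lambda+\theta\tau$, return the gradient $g$ of $\Lambda$.
> 2. *Advance* the anchor: set $y\leftarrow(1-\theta)y+\theta x$ and $\lambda\leftarrow(1-\theta)\lambda+\theta(\tau+\varepsilon)$.
> 3. If $\lambda\le\tau+2\varepsilon$, output the last $p$ and stop the whole algorithm. Otherwise go to step 1.

Only step 2 needs the coordinates of $x$.

**Lemma 4.3.** *The anchor advances $O(\sqrt d\,L)$ times per epoch, and an output $p$ always satisfies $f(p)\le\tau+2\varepsilon$. Under (1), w.h.p. every returned $g$ satisfies (3), where $H'$ is the matrix at the time of the call.*

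*Proof.* Each advance multiplies $\lambda-\tau-\varepsilon$ by $1-\theta$, which bounds the number of advances. The oracle has error at most $\theta\varepsilon$. So a query that does not cause a return satisfies
$$f(p)\le(1-\theta)\lambda+\theta(\tau+\varepsilon). \tag{6}$$
This proves the claim about the output.

**The anchor invariant.** We claim that w.h.p., at all times, the closed convex set
$$S=\{Z\in V: f(y+\theta\rho Z)\le\lambda\}$$
has probability at least $1/2$ under $\mathcal N(V)$. By Lemma 3.4 it suffices to show probability at least $3/4$ at the moment the anchor is set.

At the start of an epoch, $H\succeq I$ gives $\mathbb E\|\theta\rho Z\|^2\le\rho^2\le1/4$. So with probability at least $3/4$ we have $f(\theta\rho Z)\le f(0)+1\le\tau+3$.

At an advance, (6) says that all $\lceil CL\rceil$ independent samples lie in the set $S$ of the new anchor. That set was determined before they were drawn. If its probability is below $3/4$, the advance happens with probability at most $(3/4)^{CL}$.

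**The cut.** Consider any query. Its noise $Z$ is fresh. By Fact 3.1, w.h.p. there is $Z'\in S$ with
$$\|Z-Z'\|_{H'}\le\zeta,\qquad \|Z'\|_{H'}\le\sqrt d+2\zeta .$$
Define
$$q=y+\theta\rho Z',\qquad e=x+\rho(Z-Z')+\theta\rho Z' .$$
Then $p=(1-\theta)q+\theta e$, and
$$\|e-x\|_{H'}\le\rho\big(\zeta+\theta(\sqrt d+2\zeta)\big)\le4\rho\zeta=\eta .$$
Suppose this query causes a return. Since $\Lambda$ is affine and $\Lambda(q)\le f(q)\le\lambda$, we must have $\Lambda(e)>\tau$. On the other hand, $\Lambda(x^*)\le\tau-\varepsilon$ by (1). Hence $\langle g,e-x^*\rangle>\varepsilon$. Replacing $e$ by $x$ loses at most $\eta\|g\|_{H'^{-1}}$, which gives (3). ∎

### 4.3 Implicit Center Maintenance

An epoch begins with a *snapshot* $\Phi_0,H_0,c_0$ of the state. We write $\|\cdot\|_0$ for $\|\cdot\|_{H_0}$. The cuts of the snapshot are *old*, and $A_0$ is the matrix whose columns are their normals in the snapshot.

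During the epoch some cuts become *marked*. A new cut is marked when it is added, and an old cut must be marked before it is softened. At most $k$ cuts will be marked per epoch. Let
$$V=\{z:\langle a_i,z\rangle=0\text{ for all marked }i\}.$$
This space only shrinks, and $H$ agrees with $H_0$ on it, as Section 4.2 requires.

Put $\mu=\max\{7/4,\ \omega-1/2\}$.

**Lemma 4.4.** *Suppose the state changes only by valid rounds, and at most $k$ cuts are marked per epoch. There is a data structure that w.h.p. supports the following operations in $O^*(d^\mu)$ amortized operations each.*

* *Mark$(i)$ marks an old cut.*
* *Center$()$ may be called in a round before any cut is softened. It returns an implicit point $x$ with $\|x-c\|_H\le\eta$, and the exact values of all marked cuts at $x$. The point can be used until the next Mark or Insert.*
* *Sample$(x)$ returns $x+\rho Z$ explicitly for a fresh $Z\sim\mathcal N(V)$, and the values of all old cuts at this point.*
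* *Insert$(g)$ returns $\nu\in(1\pm\frac15)\|g\|_{H^{-1}}$. The caller then specifies a new cut whose normal is a multiple of $g$.*

*It also supports Flush, which makes the current implicit point explicit, in $O^*(d^{\mu+1/4})$ amortized operations. Rebuild, which starts an epoch, takes $O^*(d^\omega)$ operations. Softening a marked cut takes constant time.*

*Proof.*

**Representation.** Every marked cut is *resolved* or *pending*. Old cuts are resolved as soon as they are marked. New cuts are pending until the next Flush. We flush automatically once $T$ cuts have been marked since the last Flush or Rebuild, and charge the cost to those cuts. So at most $T$ cuts are pending. For each marked cut we store a fixed direction and a scale, so softening changes one number.

Let $W\supseteq V$ be the common kernel of the resolved normals. Let the columns of $B$ be an $H_0$-orthonormal basis of the span of the vectors $H_0^{-1}a_i$ with $i$ resolved. Then
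$$P=I-BB^\top H_0$$
is the $H_0$-orthogonal projection onto $W$. Let the columns of $A$ be the directions of the pending cuts, and define the *core*
$$G=\bar A^\top H_0^{-1}\bar A,\qquad\text{where }\bar A=P^\top A .$$

For $v$ in the range of $G$, let $w(v)=PH_0^{-1}AG^+v$. This is the vector of $W$ that is $H_0$-orthogonal to $V$ and satisfies $A^\top w(v)=v$. Its squared length is $\|w(v)\|_0^2=v^\top G^+v$. Every point has a unique $H_0$-orthogonal decomposition
$$z=c_0+B\xi+w(v)+u,\qquad u\in V .$$
An *implicit point* is a pair $(\xi,v)$, with $u=0$.

We have $\Phi_0(z)=\Phi_0(c_0)+\|\xi\|^2+v^\top G^+v+\|u\|_0^2$. The resolved cuts depend only on $\xi$, and the pending cuts only on $(\xi,v)$. Hence
$$\Phi(z)=\Psi(\xi,v)+v^\top G^+v+\|u\|_0^2 . \tag{7}$$
Here $\Psi$ is the sum of the pending terms of $\Phi$ and of all its other terms evaluated at $c_0+B\xi$. In particular, $\Psi$ is a convex quadratic. Up to a constant, it equals $\|\xi\|^2$ plus the current terms of the marked cuts minus the snapshot terms of the old marked cuts.

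We record three consequences of (7).

* **(a)** The center has $u=0$.
* **(b)** If no cut is pending, then $P(c-c_0)=0$.
* **(c)** Comparing quadratic parts, $\|P\Delta\|_0\le\|\Delta\|_H$ for every vector $\Delta$. This remains true if $P$ is replaced by a later projection of the same epoch, since $W$ only shrinks.

**Stored data.** The *extended form* of a vector $z$ is $(z,H_0z,A_0^\top z)$. By Lemma 4.2 it has $O(dL)$ entries. We store:

* $c_0$ and the columns of $B$, in extended form;
* the inner products of all marked directions with $c_0$ and with the columns of $B$;
* the matrices $A$, $\bar A$ and $Y^\top\bar A$.

Here $Y$ is a Gaussian *sketch* as in Lemma 3.3, with covariance $H_0^{-1}$, $q=T$ and $\gamma=1/(10T)$. It has $s=\tilde O(T^3)$ columns and is replaced at each Flush. With these data, applying $P$ to a vector in extended form costs $\tilde O(dk)$, and so does applying $P^\top$ to any vector.

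**Rebuild.** We compute $c_0$, the matrix $E$ that maps $b$ to the extended form of $H_0^{-1}b$, and the product $EA_0$. We also draw the first sketch. This costs $O^*(d^\omega)$.

Gaussian vectors are produced as follows. If $h_1,h_2$ are independent standard Gaussian vectors, then $H_0^{-1}(h_1+A_0h_2)$ has covariance $H_0^{-1}$, because $H_0=I+A_0A_0^\top$. We generate such vectors in extended form, $d$ at a time, at an amortized cost of $O^*(d^{\omega-1})$ each. Each vector is used in one sketch or one Sample. Unused vectors are charged to Rebuild.

**Mark.** The vector $H_0^{-1}a_i$ is available from $EA_0$. We apply $P$ to it. If the result is nonzero, we normalize it to a vector $b$ and append $b$ to $B$. We then update
$$\bar A\leftarrow\bar A-(H_0b)(b^\top A),$$
and update $Y^\top\bar A$ using the one new product $Y^\top(H_0b)$. Including the new inner products, this costs $\tilde O(dk+dT^3)=\tilde O(d^{7/4})$.

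**The estimated core.** Let $\tilde G=(Y^\top\bar A)^\top(Y^\top\bar A)/s$, which takes $\tilde O(T^5)$ operations to compute. Each Mark, and each Insert below, makes at most one product with $Y$. The columns of $\bar A$ always lie in the span of the multiplied vectors.

So by Lemma 3.3, w.h.p. $\tilde G\in(1\pm\gamma)G$ throughout the life of the sketch, even though the cuts depend on $Y$. The two matrices then have the same range, and
$$\tilde G^+\in(1\pm\gamma')G^+,\qquad \gamma'=\frac1{9T}. \tag{8}$$

**Insert.** We append $g$ to $A$, and compute $B^\top g$, $P^\top g$ and $Y^\top P^\top g$. This costs $\tilde O(d^{7/4})$. Decomposition (7) also holds for the enlarged $A$, before the new term is added to $\Phi$.

Let $Q$ be the positive definite quadratic part of $\Psi(\xi,v)+v^\top G^+v$, with $v$ written in a basis of the range of $G$. Let $\tilde Q$ be the same matrix with $\tilde G$ in place of $G$. By (8), $\tilde Q\in(1\pm\gamma')Q$.

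The functional $\langle g,\cdot\rangle$ vanishes on $V$ and has a known coefficient vector $l$ in the coordinates $(\xi,v)$. Thus $\|g\|_{H^{-1}}^2=l^\top Q^{-1}l$, and we return $\nu=(l^\top\tilde Q^{-1}l)^{1/2}$. Forming and inverting $\tilde Q$ from the stored data costs $O^*(k^\omega)$. This is $O^*(d^\mu)$, since $3\omega/4\le\omega-1/2$.

**Center.** We return the minimizer $x$ of $\Psi(\xi,v)+v^\top\tilde G^+v$, at the same cost. The values of the marked cuts are known affine functions of $(\xi,v)$.

To bound the error, we first show that the implicit part of $c$ is short:
$$\|P(c-c_0)\|_0\le7\eta T. \tag{9}$$
If nothing is pending, this follows from (b). Otherwise the pending cuts come from the last $t\le T$ rounds. Just before the oldest of them was inserted, (b) applied to the center at that time.

By (4) and (c), that insertion moved the center by a vector whose projection has length at most $7\eta$. By (R1), (4) and (c), each later round contributed at most $5\eta$. This proves (9).

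Now let $\Delta=x-c$ in the coordinates $(\xi,v)$, and let $v_c$ be the $v$-coordinate of $c$. The two optimality conditions give
$$\Delta^\top\tilde Q\Delta=-\Delta_v^\top(\tilde G^+-G^+)v_c .$$
By (8) and (c),
$$(1-\gamma')\|x-c\|_H^2\le\gamma'\,\|x-c\|_H\,\|w(v_c)\|_0 .$$
Since $w(v_c)=P(c-c_0)$ and $\gamma'/(1-\gamma')\le1/(8T)$, inequality (9) gives $\|x-c\|_H\le\eta$. Using (c) again, the returned point $(\xi,v)$ satisfies
$$\|w(v)\|_0\le8\eta T\le T. \tag{10}$$

**Sample.** Let $x=(\xi,v)$. Take a matrix $X$ of $s'$ fresh Gaussian vectors with covariance $H_0^{-1}$, where
$$s'=\big\lceil36(\sqrt T+\zeta)^2+2T^2/\rho^2\big\rceil=\tilde O(T^2).$$
Compute $M=\bar A^\top X$. By Lemma 3.3, w.h.p. $MM^\top/s'\in(1\pm\frac12)G$. Then $M\alpha=v$ is solvable, and by (10) its shortest solution has squared length
$$v^\top(MM^\top)^+v\le2T^2/s'\le\rho^2 .$$
Since $s'>T$, the kernel of $M$ is nontrivial. Adding a kernel vector gives a solution $\alpha$ with $\|\alpha\|=\rho$ exactly. We choose it as a function of $M$ and $v$ only, and return
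$$c_0+B\xi+P(X\alpha).$$

We check the distribution of this point. The columns $PX_j$ are independent with law $\mathcal N(W)$, and $A^\top PX_j=M_j$. So
$$PX_j=w(M_j)+Z_j,$$
where the $Z_j$ have law $\mathcal N(V)$. Orthogonal components of a standard Gaussian are independent, so the $Z_j$ are independent of each other and of $M$. By linearity,
$$PX\alpha=w(v)+\sum_j\alpha_jZ_j .$$
Conditioned on $M$, the last sum has exactly the law of $\rho Z$ with $Z\sim\mathcal N(V)$.

The result is computed in extended form, which gives the values of the old cuts. The cost is $O^*(T^2d^{\omega-1})$ for $X$, $\tilde O(dT^3)$ for $M$ and $\alpha$, and $\tilde O(dk)$ for the rest. The total is $O^*(d^\mu)$.

**Flush.** We compute $EA$ by one rectangular product in $O^*(d^2)$ operations. This gives $H_0^{-1}A$, hence the exact core $G$ and the explicit vector $w(v)$.

We then resolve all pending cuts by Gram–Schmidt in $\tilde O(Tdk)=\tilde O(d^2)$ operations. The current point is re-expressed by $\xi=B^\top H_0(x-c_0)$. Finally we draw a new sketch in $O^*(T^3d^{\omega-1})=O^*(d^{\omega-1/4})$ operations. ∎

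### 4.4 Combining the Components

> **Algorithm 2: ReachTarget$(\tau)$**
>
> Start with no cuts, call Rebuild, and set the anchor to $(0,\tau+3)$. Repeat the following round.
>
> 1. Let $x^\circ\leftarrow$ Center$()$ and $\tilde x\leftarrow$ Sample$(x^\circ)$. Let $J$ be the set of unmarked cuts with $\ell_i(\tilde x)\ge0.63$.
> 2. If the number of marked cuts plus $|J|$ is less than $k$:
>    * Mark the cuts of $J$ and let $x\leftarrow$ Center$()$.
>    * Soften at $x$ every marked cut with $\ell_i(x)\ge3/5$.
>
>    Otherwise:
>    * Compute $x=c$ from scratch, and soften at $x$ every cut with $\ell_i(x)\ge3/5$.
>    * Call Rebuild and reset the anchor.
> 3. Let $g\leftarrow$ Separate$(x)$, calling Flush before each advance of the anchor.
> 4. Let $\hat x\leftarrow$ Sample$(x)$ and $\nu\leftarrow$ Insert$(g)$. Add the cut
> $$\ell(z)=2\eta^2-\frac{3\eta}{4\nu}\langle g,z-\hat x\rangle .$$

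In the second branch of step 2, softening does not move the center, by (2). So $x$ equals the new $c_0$ and is trivially an implicit point. The test in step 2 ensures that at most $k$ cuts are marked per epoch.

*Proof of Theorem 4.1.* Assume (1) for now.

**Validity.** We show by induction that w.h.p. all rounds are valid. We will use the following consequence of Fact 3.1: for a vector $a$ fixed before $Z\sim\mathcal N(V)$ is drawn, w.h.p.
$$|\langle a,\rho Z\rangle|\le\rho\zeta\|a\|_{H^{-1}}\le\eta\|a\|_{H^{-1}}, \tag{11}$$
where $H$ is the current matrix.

Condition (R1) holds by Lemma 4.4. Its analysis of Center uses only the validity of earlier rounds.

Condition (R2) is immediate in the second branch of step 2. In the first branch, $x$ and $x^\circ$ are both within distance $\eta$ of $c$ in the norm of $H$. With (11), this gives $|\ell_i(x)-\ell_i(\tilde x)|\le3\eta$ for every cut that was unmarked in step 1.

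A cut that stays unmarked therefore has $\ell_i(x)<0.645<2/3$, and (R2) holds. Moreover, in either branch every cut of $J$ has $\ell_i(x)\ge0.615$, so it is softened.

For (R3), inequality (3) holds by Lemma 4.3. In particular $g\ne0$. The accuracy of $\nu$ gives $\|a\|_{H'^{-1}}\in[\eta/2,\eta]$. The sample $\hat x$ is drawn after $g$ is known, so (11) gives $|\ell(x)-2\eta^2|\le\eta^2$.

By Lemma 4.2 there cannot be more than $O(dL)$ valid rounds. So the algorithm stops within that many rounds, and by Lemma 4.3 its output satisfies $f(p)\le\tau+2\varepsilon$.

**Cost.** When an epoch ends, the marked cuts and the cuts of $J$ together number at least $k$. Each of them was added or softened during that epoch or at its end. By Lemma 4.2 there are thus $O(dL/k)=O(d^{1/4}L)$ epochs. By Lemma 4.3 there are $O(d^{3/4}L^2)$ advances.

Each round and each advance accounts for $O(L)$ oracle calls. This gives $O(dL^2+d^{3/4}L^3)$ calls. The number of Mark, Center, Sample and Insert operations is $\tilde O(d)$. By Lemma 4.4 the total number of arithmetic operations is
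$$O^*\big(d\cdot d^\mu+d^{3/4}\cdot d^{\mu+1/4}+d^{1/4}\cdot d^\omega\big)=O^*\big(d^{11/4}+d^{\omega+1/2}\big).$$

Every query is a convex combination of $0$ and points $x$ of the rounds, plus noise that w.h.p. has norm at most 1. So it has norm $O(\sqrt{dL})$.

**Removing the promise.** We let ReachTarget report failure if it is about to exceed any of these bounds, or if an operation is undefined. Whether or not (1) holds, an output has value at most $\tau+2\varepsilon$, by (6). A failure means w.h.p. that $f(x^*)>\tau-\varepsilon$.

Query the origin, and let $\hat f=\Lambda(0)$. Start with the interval $[\tau_-,\tau_+]=[\hat f-1,\hat f]$, all of whose points are at least $f(0)-2$. We maintain that $f(x^*)\ge\tau_--\varepsilon$ and that we know a point of value at most $\tau_++2\varepsilon$. Initially the origin is such a point.

We run ReachTarget at the midpoint of the interval. The midpoint replaces $\tau_+$ on success and $\tau_-$ on failure. After $O(L)$ runs we have $\tau_+-\tau_-\le\varepsilon$, and the known point has value at most $f(x^*)+4\varepsilon$. ∎

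### 4.5 Applications

**Optimization from separation.** A separation oracle for a convex body $K$ either confirms that $p\in K$, or returns $h\neq0$ with $\langle h,z\rangle\le\langle h,p\rangle$ for all $z\in K$.

**Corollary 4.5.** *Let $K\subseteq\mathbb R^d$ be a convex body that lies in the unit ball and contains the ball of radius $r$ around the origin. Let $\|b\|\le1$. With probability at least $1-\varepsilon/d$, we can find a point of $K$ that maximizes $\langle b,\cdot\rangle$ up to additive error $\varepsilon$. Up to powers of $\log(d/(r\varepsilon))$, this takes $d$ separation queries and $d^{11/4+o(1)}$ operations.*

*Proof.* Let $\varphi(z)=\inf\{t>0:z\in tK\}$ be the gauge of $K$. It is $(1/r)$-Lipschitz, so
$$f(z)=\tfrac r2\big(-\langle b,z\rangle+\max\{0,\varphi(z)-1\}\big)$$
is convex and 1-Lipschitz. If $z\notin K$, then $f(z)\ge f(z/\varphi(z))$. Thus $f$ has a minimizer in $K$.

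We implement the oracle for $f$. At $p\in K$ we return the linear part of $f$. At $p\notin K$, bisection on $[1,\|p\|/r]$ finds $t_1<t_2\le t_1+\delta$ with $p/t_1\notin K$ and $p/t_2\in K$.

Scale the vector $h$ that separates $p/t_1$ so that $\langle h,p\rangle=t_1$. Then $\langle h,\cdot\rangle\le\varphi$ and $\langle h,p\rangle\ge\varphi(p)-\delta$. So $\frac r2(\langle h-b,\cdot\rangle-1)$ is a valid answer of a $\delta$-oracle. The query points have norm $\tilde O(\sqrt d)$, so each answer needs only logarithmically many separation queries.

Apply Theorem 4.1 with accuracy parameter $r\varepsilon/16$. If the result $z$ is outside $K$, then $z/\varphi(z)$ is $(\varepsilon/2)$-optimal. One more bisection finds a point of $K$ within distance $\varepsilon/2$ of it. ∎

**Submodular function minimization.**

**Corollary 4.6.** *Let $F:2^{[n]}\to\mathbb Z$ be submodular, with $F(\emptyset)=0$ and $|F|\le M$. With probability at least $1-1/n$, a minimizer of $F$ can be found using $n^2\log^{O(1)}(nM)$ evaluations and $n^{11/4+o(1)}\log^{O(1)}(nM)$ other operations.*

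*Proof.* We use standard properties of the Lovász extension $\hat F:\mathbb R^n\to\mathbb R$ [Lov83]. It is convex and $2M\sqrt n$-Lipschitz. Its value and a subgradient are obtained by one sort and $n$ evaluations. Its minimum over $[0,1]^n$ is $\min F$, and every $z\in[0,1]^n$ has a threshold set of value at most $\hat F(z)$.

The function $\hat F(z)+2M\sqrt n\,\operatorname{dist}(z,[0,1]^n)$ does not increase when $z$ is projected onto the cube. After rescaling, Theorem 4.1 with $\varepsilon=1/\operatorname{poly}(nM)$ minimizes it up to additive error $1/2$. We project the result onto the cube and take its best threshold set. This set is optimal because $F$ is integral. ∎

## 5 Open Problems

**A smaller exponent.** Our bound does not improve if $\omega<9/4$. Longer epochs make the explicit correction more expensive to apply, and shorter epochs require more anchor moves. Can another implicit level avoid this trade-off?

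**Logarithmic factors.** We lose factors in the binary search and in the repeated test of Algorithm 1. Is subcubic time possible with only $O(d\log(d/\varepsilon))$ oracle calls?

**Derandomization and bit complexity.** Randomness is essential to the way we produce query points, and we do not know a deterministic algorithm with our bounds. We have also not analyzed the numerical precision that the algorithm needs.

## References

* [ADW+25] J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
* [AV95] D. Atkinson, P. Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. Math. Programming, 1995.
* [BJL+19] S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, A. Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS 2019.
* [BNS19] J. van den Brand, D. Nanongkai, T. Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. FOCS 2019.
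* [CCG05] N. Cesa-Bianchi, A. Conconi, C. Gentile. A second-order perceptron algorithm. SIAM J. Comput., 2005.
* [CLS19] M. B. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
* [Cop97] D. Coppersmith. Rectangular matrix multiplication revisited. J. Complexity, 1997.
* [DBW12] J. Duchi, P. Bartlett, M. Wainwright. Randomized smoothing for stochastic optimization. SIAM J. Optim., 2012.
* [DS01] K. Davidson, S. Szarek. Local operator theory, random matrices and Banach spaces. Handbook of the Geometry of Banach Spaces I, 2001.
* [Eve94] G. Evensen. Sequential data assimilation with a nonlinear quasi-geostrophic model using Monte Carlo methods to forecast error statistics. J. Geophys. Res., 1994.
* [HKNS15] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
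* [JLSW20] H. Jiang, Y. T. Lee, Z. Song, S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. STOC 2020.
* [JSWZ21] S. Jiang, Z. Song, O. Weinstein, H. Zhang. A faster algorithm for solving general LPs. STOC 2021.
* [Lan15] G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. Math. Programming, 2015.
* [Led01] M. Ledoux. The Concentration of Measure Phenomenon. AMS, 2001.
* [Lov83] L. Lovász. Submodular functions and convexity. Mathematical Programming: The State of the Art, 1983.
* [LSW15] Y. T. Lee, A. Sidford, S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS 2015.
* [NY83] A. Nemirovski, D. Yudin. Problem Complexity and Method Efficiency in Optimization. Wiley, 1983.
* [Ope26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
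* [Pas26] R. Pass. Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$. arXiv:2610.28627.
* [SWYZ19] X. Sun, D. Woodruff, G. Yang, J. Zhang. Querying a matrix through matrix-vector products. ICALP 2019.
* [Vai89] P. Vaidya. A new algorithm for minimizing convex functions over convex sets. FOCS 1989.
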